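\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{op}[thm]{Open Problem}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\XX}{\mathbf{X}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\mean}[1]{\frac{1}{|#1|}\int_{#1}}

\begin{document}

\title[Partial regularity of sub-Riemannian distances]{Partial regularity for sub-Riemannian distance functions and Hamilton-Jacobi equations in arbitrary step}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that the distance to any closed set, for any smooth system of H\"ormander vector fields, is horizontally differentiable outside a set of positive Hausdorff codimension, and that its horizontal gradient belongs to a fractional Sobolev space. The same is true of viscosity solutions of uniformly convex subelliptic Hamilton-Jacobi equations. Nothing is assumed about abnormal minimizers. We also show that in step $s\geq 3$ the singular set can have codimension at most $2/s$.
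\end{abstract}

\maketitle

\section{Introduction}

This paper answers two questions about Carnot-Carath\'eodory distances. The first is whether the set where such a distance fails to be horizontally differentiable, which is known to be negligible, must have dimension smaller than that of the ambient space. The second is whether the subelliptic eikonal equation has a regularizing effect on the horizontal gradient of its solutions. We show that both answers are affirmative for every system of smooth vector fields satisfying H\"ormander's condition. We also show that the Riemannian bound, codimension one, is false in every step greater than two. We begin by reviewing what is known.

On a Riemannian manifold the distance $d_A$ to a closed set $A$ is locally semiconcave off $A$. Hence its gradient is locally of bounded variation there, and its singular set has codimension at least one; see \cite{CS, MaMe}. Now let $X=(X_1,\dots,X_m)$ be H\"ormander vector fields on an $n$-dimensional manifold, and measure $d_A$ with the associated Carnot-Carath\'eodory distance. Then $d_A$ is a viscosity solution of $|Xu|=1$ off $A$. Like every Lipschitz function, it has horizontal derivatives almost everywhere \cite{Pansu, MSC}. But even on the real line a Lipschitz function can be nondifferentiable on a set of full dimension, and its derivative need not lie in any fractional Sobolev space.

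The obstacle to going further is the presence of abnormal minimizers. In their absence semiconcavity survives, as Cannarsa and Rifford showed \cite{CR}; see also \cite{ACS1}. In Carnot groups of step two, Dragoni, Liu and Zhang \cite{DLZ} proved that the squared distance is semiconcave along horizontal lines, and this property underlies Chatzakou's recent study \cite{Chatzakou} of the horizontal singular set of $d_A$ in those groups. It fails already in the Engel group, which has step three \cite{MoMo}. In arbitrary step, Agrachev \cite{Agrachev} proved that the distance to a point is smooth on a dense open set, and Albano, Cannarsa and Scarinci \cite{ACS2} treated the distance to the boundary of a smooth domain, for which they obtained smoothness off a closed set of measure zero. These results give no bound on the dimension of the exceptional set. Estimates of Dorronsoro type, which are used in arbitrary step in \cite{HZ}, hold for all Lipschitz functions, and so cannot give a power rate of affine approximation. Finally, Le Donne and Lokutsievskiy \cite{LL} have obtained Besov regularity of each individual geodesic, which is a statement about a single curve and not about the way geodesics vary with their endpoints. As far as we know, both questions above were open for general Carnot groups, even when $A$ is a point.

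Our main results are Theorems \ref{main} and \ref{partial} in Section 4. They concern viscosity solutions of
$$
X_0u+H(x,Xu)=0,
$$
where $H$ is uniformly convex and $C^{1,1}$ in the gradient and H\"older continuous in $x$. The drift $X_0$ may be zero; if it is not, we assume that $u$ is locally Lipschitz along the fields. We prove that the error in the best horizontally affine approximation of $u$ at scale $r$ is, on average, $O(r^{1+\alpha})$ for some $\alpha>0$. It follows that there is $\sigma>0$ such that
$$
X_iu\in W^{\sigma,1}_{\rm loc}\quad (0\leq i\leq m),
$$
and such that $u$ has a horizontal expansion of order $1+\sigma$ at every point outside a set of Hausdorff dimension at most $n-\sigma$. For the eikonal equation, $\sigma$ depends only on the number of fields and on the step. The fields need not be analytic, independent or equiregular. Our exponent comes from a compactness argument and is not explicit. The results concern horizontal derivatives only, and we make no claim about the minimizing Sard conjecture.

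The core of the proof is in Section 3, where we study the model equation $Z_0v+H(Zv)=0$ on the free nilpotent group generated by $Z_0,\dots,Z_m$. We treat the drift as a free generator even if $X_0=0$. The equation then has Galilean symmetries and a two-parameter group of dilations, so a solution which is close to an affine one can be rescaled into a bounded solution of an equation of the same kind. The associated control system is not locally controllable, and we have no equicontinuity for its bounded solutions. However, its reachable sets have interior points. This is enough to turn $L^1$ estimates into uniform ones, and so to improve the flatness of a solution on most of its domain. The remaining part is controlled by an energy estimate, and the process can be iterated.

Several ingredients have precedents. Passing to a free nilpotent group is the idea of Rothschild and Stein \cite{RS}. For Euclidean Hamilton-Jacobi equations, an inhomogeneous scaling that leads from a stationary equation to an evolution equation was used by Andersson, Shahgholian and Weiss \cite{ASW}, and Cardaliaguet, Porretta and Tonon \cite{CPT} combined energy estimates with intrinsic scaling to obtain higher integrability of first derivatives.

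In Section 5 we apply the results to distance functions and minimizing geodesics. We then construct, for each $s\geq3$, a compact subset of a Carnot group of step $s$ and dimension $n$ whose distance function has a singular set of dimension at least $n-2/s$. Thus no positive codimension is valid in all steps.

\medskip

\section{Preliminaries and tools}

Here we fix the notation and collect the standard facts that the proofs rely on. Hausdorff dimension refers to the Euclidean metric unless we say otherwise.

\medskip

\noindent{\bf Vector fields and horizontal differentiability}

Let $\Omega\subset\R^n$ be open and connected, and let $X_0,X_1,\dots,X_m$ be $C^\infty$ vector fields on $\Omega$ whose brackets of length at most $s$ span $\R^n$ at every point. We allow $X_0=0$. We write $X=(X_1,\dots,X_m)$ and $\XX=(X_0,X)$.

A {\em control} is a function $h\in L^1([0,T];\R^{m+1})$, for some $T>0$. We put $\|h\|=\int|h|$ and $\bar h=\int h$. We denote by $E_x(h)$ the endpoint of the solution of $\dot x=\sum h_iX_i(x)$ which starts at $x$. The Carnot-Carath\'eodory distance is $d(x,x')=\inf\{\|h\|: E_x(h)=x'\}$. On compact sets one has \cite{NSW}
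\begin{equation}\label{ballbox}
C^{-1}|x-x'|\leq d(x,x')\leq C|x-x'|^{1/s}.
\end{equation}

\begin{defn}
A function $u$ is {\em horizontally differentiable} at $x$ if there is $q\in\R^{m+1}$ such that
$$
u(E_x(h))=u(x)+q\cdot\bar h+o(\|h\|)\quad\text{as }\|h\|\to0.
$$
It is {\em horizontally $C^{1,\sigma}$ at $x$} if the remainder is $O(\|h\|^{1+\sigma})$. The {\em singular set} of $u$ consists of the points where $u$ is not horizontally differentiable. The {\em flatness} of $u$ at the point $x$ and scale $r$ is
$$
\beta_u(x,r)=\frac1r\,\inf_{q\in\R^{m+1}}\ \sup_{\|h\|\leq r}\big|u(E_x(h))-u(x)-q\cdot\bar h\big|.
$$
\end{defn}
In a Carnot group, horizontal differentiability is differentiability in the sense of Pansu.

\medskip

\noindent{\bf Hamiltonians and optimality principles}

Fix $\Lambda\geq1$ and $\gamma\in(0,1]$. Let $\mathcal H$ be the class of functions $H:\R^m\to\R$ such that $H(p)-|p|^2/(2\Lambda)$ and $\Lambda|p|^2/2-H(p)$ are convex. Such a function has a $\Lambda$-Lipschitz gradient. We call it {\em normalized} if $H(0)=0$ and $DH(0)=0$. In that case $H(p)\geq|p|^2/(2\Lambda)$ and $|DH(p)|\leq\Lambda|p|$.

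We say that $H:\Omega\times\R^m\to\R$ is {\em admissible} if $H(x,\cdot)\in\mathcal H$ for every $x$ and, on each compact subset of $\Omega$,
$$
|H(x,p)-H(x',p)|\leq C\,d(x,x')^\gamma(1+|p|^2).
$$
Let $L(x,a)=\sup_p\{a\cdot p-H(x,p)\}$. On compact sets $H(x,0)$ and $D_pH(x,0)$ are bounded, the supremum is attained at a point with $|p|\leq C(1+|a|)$, and therefore
\begin{equation}\label{lagr}
\begin{gathered}
|a|^2/(4\Lambda)-C\leq L(x,a)\leq\Lambda|a|^2+C,\\
|L(x,a)-L(x',a)|\leq C\,d(x,x')^\gamma(1+|a|^2).
\end{gathered}
\end{equation}
A continuous function $u$ is a {\em viscosity solution} of
\begin{equation}\label{HJ}
X_0u+H(x,Xu)=0\quad\text{in }\Omega
\end{equation}
if, for every $\varphi\in C^1$, the function $X_0\varphi+H(\cdot,X\varphi)$ is nonpositive at the local maxima of $u-\varphi$ and nonnegative at its local minima. By a {\em path} we mean a trajectory $x:[0,T]\to\Omega$ whose control has the form $(1,a)$, with $a\in L^2([0,T];\R^m)$. Its {\em action} is $\int_0^TL(x(t),a(t))\,dt$.

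The next lemma is a local form of the classical optimality principles \cite{BCD}. We include the proof, whose second part is the proximal aiming argument of \cite{CLSW}.

\begin{lem}\label{optimality}
Let $H$ be admissible and let $u$ be a viscosity solution of \eqref{HJ}.
\begin{enumerate}
\item For every path, $u(x(T))-u(x(0))$ is at most the action. In particular, if $X_0=0$ then $u$ is locally $d$-Lipschitz.
\item Suppose that $u$ is locally $d$-Lipschitz, and let $K\subset\Omega$ be compact. There are $R,T_0>0$ such that, for $x\in K$ and $0<T\leq T_0$,
$$
u(x)=\inf\Big\{u(x(0))+\int_0^TL(x(t),a(t))\,dt\Big\},
$$
where the infimum is over the paths with $x(T)=x$ and $|a|\leq R$.
\end{enumerate}
\end{lem}
\begin{proof}
Write $Y_a=X_0+a\cdot X$. Let $V$ be a compact neighborhood of the path in case (1), and of $K$ in case (2). For $z$ in a smaller neighborhood put
$$
u^\varepsilon(z)=\max_{y\in V}\Big(u(y)-\frac{|z-y|^2}{2\varepsilon}\Big),\qquad
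u_\varepsilon(z)=\min_{y\in V}\Big(u(y)+\frac{|z-y|^2}{2\varepsilon}\Big).
$$
These functions are Lipschitz and tend uniformly to $u$ as $\varepsilon\to0$. The optimal points $y$ satisfy $|z-y|^2/\varepsilon\to0$ uniformly, so they are interior to $V$. Below, $o(1)$ denotes quantities that tend to zero uniformly as $\varepsilon\to0$.

(1) By truncation and \eqref{lagr} we may assume that $|a|\leq R$ for some $R$. If $u^\varepsilon$ is differentiable at $z$, then $\xi=Du^\varepsilon(z)=(y-z)/\varepsilon$ is the gradient of a function touching $u$ from above at $y$. Hence $\xi\cdot Y_a(y)\leq L(y,a)$ for all $a$. Since $|\xi||z-y|=o(1)$, we get $Y_au^\varepsilon\leq L(\cdot,a)+o(1)$ almost everywhere, for all $|a|\leq R$. A sufficiently fine mollification of $u^\varepsilon$ satisfies such an inequality everywhere. We integrate it along the path and let $\varepsilon\to0$. If $X_0=0$, controls with $|a|=1$ give the Lipschitz bound.

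(2) Let $y$ be optimal for $u_\varepsilon(z)$. Then $\xi=(z-y)/\varepsilon$ is the gradient of a function touching $u$ from below at $y$. As $u$ is Lipschitz along the integral curves of $X_i$, the vector $p=(\xi\cdot X_i(y))_{i\geq1}$ is bounded independently of $z$ and $\varepsilon$. So $a=D_pH(y,p)$ satisfies $|a|\leq R$ for a fixed $R$, and the equation gives $\xi\cdot Y_a(y)\geq L(y,a)$. Moreover $u_\varepsilon(z+w)\leq u_\varepsilon(z)+\xi\cdot w+|w|^2/(2\varepsilon)$. It follows that
$$
u_\varepsilon(e^{-\eta Y_a}z)+\eta L(z,a)\leq u_\varepsilon(z)+\eta\,o(1)+C_\varepsilon\eta^2 .
$$
Take $\eta=T/k$ and repeat this step $k$ times, starting from $x$. If $T_0$ is small the resulting path stays near $K$. Letting $k\to\infty$ and then $\varepsilon\to0$, we see that the infimum is at most $u(x)$. The opposite inequality is (1).
\end{proof}

\medskip

\noindent{\bf The free nilpotent group}

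Let $F$ be the simply connected free nilpotent Lie group of step $s$ with $m+1$ generators $Z_0,\dots,Z_m$, regarded as left-invariant vector fields. Put $Z=(Z_1,\dots,Z_m)$ and $\ZZ=(Z_0,Z)$. The distance $d$ and the flatness $\beta$ are defined on $F$ by means of $\ZZ$. We denote the identity by $e$, the dilations by $\delta_r$, and the open balls by $B(z,r)=zB_r$. Haar measure is invariant under left and right translations and under inversion, and $|B_r|=r^N|B_1|$, where $N=N(m,s)$.

Let $S(h)\in F$ be the endpoint of the trajectory issuing from $e$ with control $h$. Let $\pi=(t,\xi):F\to\R\times\R^m$ be the homomorphism given by $\pi(S(h))=\bar h$. A function of the form $\ell=c+q\cdot\pi$ is called {\em affine}; it satisfies $\ZZ\ell=q$. We shall use the following facts.

\smallskip

\noindent (F1) Since $F$ is free, every invertible linear map of ${\rm span}(Z_0,\dots,Z_m)\simeq\R^{m+1}$ extends to an automorphism of $F$. The Lipschitz constant of this automorphism is the operator norm of the linear map.

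\smallskip

\noindent (F2) If $w\in L^1(B(z,3r))$ and $\ZZ w$ is a finite measure, then
$$
\int_{B(z,r)}|w-w_{B(z,r)}|\leq Cr\,|\ZZ w|(B(z,3r)),
$$
where $w_B$ is the mean of $w$ on $B$. This is the Poincar\'e inequality \cite{Jerison}, extended by mollification. By approximation with step functions, it implies that a set of functions which is bounded in $L^\infty(B_4)$, and on which $|\ZZ w|(B_4)$ is bounded, is relatively compact in $L^1(B_3)$.

\smallskip

\noindent (F3) Let $w\in L^1_{\rm loc}$, suppose that $\ZZ w$ is a measure, and let $q$ be the density of its absolutely continuous part. Then for almost every $z$,
$$
\inf_{c\in\R}\ \mean{B(z,r)}|w-c-q(z)\cdot\pi|=o(r)\quad\text{as }r\to0.
$$
This follows from (F2), applied to $w-q(z)\cdot\pi$, and Lebesgue's differentiation theorem; see \cite{AM}.

\smallskip

\noindent (F4) Put $V_0=Z_0$ and $V_i=Z_0+Z_i$ for $1\leq i\leq m$. The set of products
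$$
\exp(t_1V_{i_1})\cdots\exp(t_kV_{i_k}),\qquad t_j\geq0,\quad \textstyle\sum t_j\leq 1/2,
$$
contains a nonempty open set $W$. This is Krener's accessibility theorem \cite{Krener}, which applies because the $V_i$ generate the Lie algebra of $F$.

\medskip

\section{Improvement of flatness on the free group}

In this section we consider the equation
\begin{equation}\label{model}
Z_0v+H(Zv)=0,\qquad H\in\mathcal H,
\end{equation}
on open subsets of $F$. By a {\em solution} we mean a viscosity solution which is locally Lipschitz in the Euclidean sense. It satisfies \eqref{model} almost everywhere, by Rademacher's theorem. No estimate will involve the Lipschitz constant: throughout the section, the constants $C$ depend only on $m$, $s$ and $\Lambda$. Up to additive constants, the affine solutions of \eqref{model} are
$$
\ell_p=p\cdot\xi-H(p)\,t,\qquad p\in\R^m.
$$
Let $\mathcal N$ be the set of functions $v:B_5\to[-1,1]$ that are solutions of \eqref{model} for some normalized $H\in\mathcal H$. For $0<r\leq1$ define
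$$
\Phi(r)=\sup\Big\{\mean{B_1}\beta_v(z,r')^{1/4}\,dz:\ v\in\mathcal N,\ 0<r'\leq r\Big\}.
$$

\begin{thm}\label{decay}
There are $\alpha_0\in(0,1/4]$ and $C$, depending only on $m,s,\Lambda$, such that $\Phi(r)\leq Cr^{\alpha_0}$ for $0<r\leq1$.
\end{thm}

The proof requires three lemmas. The first one expresses the symmetries of the equation.

\begin{lem}[Rescaling]\label{rescaling}
Let $H\in\mathcal H$, not necessarily normalized, and let $v$ be a solution of \eqref{model} on $B(z_0,2\rho)$. Let $p\in\R^m$, $c\in\R$, $\theta>0$ and $k\geq1+|DH(p)|+\theta$ be such that
$$
|v-\ell_p-c|\leq\frac{\theta^2\rho}{6k}\quad\text{on }B(z_0,2\rho).
$$
Then, for $0<r\leq\theta\rho/(6k^2)$,
$$
\int_{B(z_0,\rho)}\beta_v(z,r)^{1/4}\,dz\leq|B_{2\rho}|\,(\theta k)^{1/4}\,\Phi\Big(\frac{6k^2r}{\theta\rho}\Big).
$$
\end{lem}
\begin{proof}
Put $\tau=\rho/(6k)$ and $b=DH(p)$. Let $\Psi$ be the automorphism determined by
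$$
Z_0\mapsto\tau(Z_0+b\cdot Z),\qquad Z_i\mapsto\theta\tau Z_i\quad(1\leq i\leq m).
$$
On $\R\times\R^m$ this is the map $(t,\xi)\mapsto\tau(t,tb+\theta\xi)$, with inverse $(t,\xi)\mapsto(\theta\tau)^{-1}(\theta t,\xi-tb)$. By (F1), $\Psi$ is $\rho/6$-Lipschitz and $\Psi^{-1}$ is $k/(\theta\tau)$-Lipschitz.

For $z\in B(z_0,7\rho/6)$ we have $z\Psi(B_5)\subset B(z_0,2\rho)$. So we may define
$$
v_z(y)=\frac{(v-\ell_p-c)(z\Psi(y))}{\theta^2\tau},\qquad y\in B_5,
$$
and $|v_z|\leq1$. At corresponding points,
$$
Zv=p+\theta Zv_z,\qquad Z_0v=-H(p)-\theta\,b\cdot Zv_z+\theta^2Z_0v_z,
$$
and test functions transform in the same way. Thus $v_z$ solves \eqref{model} with the Hamiltonian
$$
\widetilde H(p')=\theta^{-2}\big(H(p+\theta p')-H(p)-\theta\,b\cdot p'\big),
$$
which belongs to $\mathcal H$ and is normalized. That is, $v_z\in\mathcal N$.

Let $r'=kr/(\theta\tau)=6k^2r/(\theta\rho)\leq1$. Since $B_r\subset\Psi(B_{r'})$, and since translations and $\Psi$ preserve the class of affine functions, for $y\in B_1$ we have
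$$
\beta_v(z\Psi(y),r)\leq\frac{\theta^2\tau r'}{r}\,\beta_{v_z}(y,r')=\theta k\,\beta_{v_z}(y,r').
$$
For each $y\in B_1$, the right translate $B(z_0,7\rho/6)\Psi(y)$ contains $B(z_0,\rho)$. By right invariance and Fubini's theorem,
\begin{align*}
\int_{B(z_0,\rho)}\beta_v(z,r)^{1/4}\,dz
&\leq\int_{B(z_0,7\rho/6)}\mean{B_1}\beta_v(z\Psi(y),r)^{1/4}\,dy\,dz\\
&\leq|B_{2\rho}|\,(\theta k)^{1/4}\,\Phi(r').\qedhere
\end{align*}
\end{proof}

Part (2) of the next lemma is our substitute for equicontinuity.

\begin{lem}\label{basic}
Every $v\in\mathcal N$ has the following properties.
\begin{enumerate}
\item $\int_{B_4}|\ZZ v|\leq C_0$, where $C_0=C_0(m,s,\Lambda)$.
\item If $B(z,r)\subset B_5$ and $\ell$ is affine, then
$$
|v(z)-\ell(z)|\leq\frac{C}{|B_r|}\int_{B(z,r)}|v-\ell|+(\Lambda+|\ZZ\ell|)\,r.
$$
\item If $B(z,6r)\subset B_4$, then
$$
\operatorname*{osc}_{B(z,r)}v\leq Cr\Big(1+\frac1{|B_{6r}|}\int_{B(z,6r)}|\ZZ v|\Big).
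$$
\end{enumerate}
Moreover, $\Phi(1)<\infty$.
\end{lem}
\begin{proof}
(1) Let $\chi\geq0$ be smooth, compactly supported in $B_5$, and equal to $1$ on $B_4$. Then
$$
\int\chi\,H(Zv)=-\int\chi\,Z_0v=\int v\,Z_0\chi\leq C.
$$
Since $H$ is normalized, $|\ZZ v|\leq H(Zv)+|Zv|\leq C(1+H(Zv))$ almost everywhere, and (1) follows.

(2) For the fields in (F4) we have $V_iv\leq|Zv|-H(Zv)\leq\Lambda/2$ almost everywhere. By Fubini's theorem and continuity, $v$ grows at rate at most $\Lambda/2$ along every integral curve of $V_i$ in $B_5$. Let $w\in\delta_rW$. There is a concatenation of such curves going from $z$ to $zw$, and another one going from $zw^{-1}$ to $z$. Both have duration at most $r/2$ and length less than $r$, so they lie in $B(z,r)$. Writing $M=\Lambda+|\ZZ\ell|$, we get
$$
(v-\ell)(zw)-Mr\leq(v-\ell)(z)\leq(v-\ell)(zw^{-1})+Mr.
$$
Now average over $w\in\delta_rW$, a set of measure $r^N|W|$.

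(3) Apply (2) on the balls $B(y,r)$, $y\in B(z,r)$, with $\ell$ equal to the constant $v_{B(z,2r)}$, and use (F2).

Finally, if $r\leq1/2$, then (3), (1) and Fubini's theorem give $\int_{B_1}\beta_v(z,r)\,dz\leq C$. If $1/2<r\leq1$, then $\beta_v(z,r)\leq4$. Hence $\Phi(1)<\infty$.
\end{proof}

\begin{lem}[Flatness at most points]\label{flat}
Given $\varepsilon,\zeta\in(0,1)$, there is $\rho_0=\rho_0(\varepsilon,\zeta,m,s,\Lambda)>0$ with the following property. For every $v\in\mathcal N$ there are a radius $\rho\in[\rho_0,1/10]$ and a measurable set $G\subset B_2$, with $|B_2\setminus G|\leq\varepsilon$, such that for each $z\in G$ one has
$$
|v-\ell_p-c|\leq\zeta\rho\quad\text{on }B(z,3\rho)
$$
for some $c\in\R$ and some $p\in\R^m$ with $|p|\leq P:=2C_0/\varepsilon$.
\end{lem}
\begin{proof}
Let $\eta>0$ be a number to be chosen at the end. By Lemma \ref{basic}(1) and (F2), the closure $\mathcal K$ of $\mathcal N$ in $L^1(B_3)$ is compact, and $|\ZZ w|(B_3)\leq C_0$ for all $w\in\mathcal K$.

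Fix $w\in\mathcal K$. The density $q$ in (F3) satisfies $|q|\leq P$ outside a set of measure at most $\varepsilon/2$. So there are $\rho_w\in(0,1/10]$ and $G_w\subset B_2$, with $|B_2\setminus G_w|\leq\varepsilon$, such that each $z\in G_w$ admits an affine function $\ell^z$ with
$$
|\ZZ\ell^z|\leq P,\qquad\mean{B(z,4\rho_w)}|w-\ell^z|\leq\eta\rho_w.
$$
The balls of $L^1(B_3)$ with centers $w$ and radii $\eta\rho_w|B_{4\rho_w}|$ cover $\mathcal K$. Take a finite subcover, and let $\rho_0$ be the least of the corresponding numbers $\rho_w$.

A given $v\in\mathcal N$ lies in one of these finitely many balls. If $w$ is its center, set $\rho=\rho_w$ and $G=G_w$. For $z\in G$, the mean of $|v-\ell^z|$ on $B(z,4\rho)$ is at most $2\eta\rho$. Applying Lemma \ref{basic}(2) on balls of radius $\mu\rho$, where $0<\mu<1$, we obtain
\begin{equation}\label{omega}
|v-\ell^z|\leq\omega\rho\quad\text{on }B(z,3\rho),\qquad\omega:=C\mu^{-N}\eta+(\Lambda+P)\mu.
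\end{equation}
We shall choose $\mu$ and $\eta$ so that $\omega\leq1$.

It remains to replace $\ell^z$ by an affine solution. Write $\ZZ\ell^z=(q_0,p)$. Fix a smooth function $\chi:F\to[0,1]$ with $\chi(e)=0$ and $\chi=1$ off $B_{1/2}$, and put $\psi(y)=3\omega\rho\,\chi(\delta_{1/\rho}(z^{-1}y))$. Then $|\ZZ\psi|\leq C\omega$. By \eqref{omega}, the function $v-\ell^z-\psi$ has a local maximum in $B(z,\rho)$, and $v-\ell^z+\psi$ has a local minimum there. The two viscosity inequalities yield
$$
|q_0+H(p)|\leq C(1+P)\omega.
$$
Since $\ell^z-\ell_p$ equals $(q_0+H(p))t$ plus a constant, there is $c$ such that $|v-\ell_p-c|\leq C(1+P)\omega\rho$ on $B(z,3\rho)$. We choose first $\mu$, and then $\eta$, so small that $\omega\leq1$ and $C(1+P)\omega\leq\zeta$.
\end{proof}

\medskip

\begin{center}
{\bf Proof of Theorem \ref{decay}.}
\end{center}

Let $\varepsilon\in(0,1)$; the constants $C$ below do not depend on it. Put
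$$
P=2C_0/\varepsilon,\qquad k=2+\Lambda P,\qquad\theta=\varepsilon/k,\qquad\zeta=\theta^2/(6k).
$$
Let $v\in\mathcal N$, and take $\rho_0$, $\rho$ and $G$ from Lemma \ref{flat}. Let $\{z_j\}$ be a maximal $\rho$-separated subset of $B_1$. It has at most $C\rho^{-N}$ points. The balls $B(z_j,\rho)$ cover $B_1$, the balls $B(z_j,\rho/2)\subset B_2$ are disjoint, and the balls $B(z_j,12\rho)\subset B_4$ have overlap at most $C$. Call $j$ {\em good} if $B(z_j,\rho/2)$ meets $G$, and {\em bad} otherwise.

\smallskip

\noindent{\bf Good indices.} If $z\in G\cap B(z_j,\rho/2)$, then $B(z_j,2\rho)\subset B(z,3\rho)$. The vector $p$ given by Lemma \ref{flat} satisfies $1+|DH(p)|+\theta\leq k$. Hence Lemma \ref{rescaling} applies on $B(z_j,2\rho)$ with the parameters $\theta,k$, and
$$
(\theta k)^{1/4}=\varepsilon^{1/4}.
$$

\noindent{\bf Bad indices.} By Lemma \ref{basic}(3) we have $|v-v(z_j)|\leq M_j\rho$ on $B(z_j,2\rho)$, where
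$$
M_j=C\Big(1+\rho^{-N}\int_{B(z_j,12\rho)}|\ZZ v|\Big),\qquad 1\leq M_j\leq C\rho_0^{-N}.
$$
So Lemma \ref{rescaling} applies with $p=0$, $\theta_j=12M_j$ and $k_j=2\theta_j$, and $(\theta_jk_j)^{1/4}\leq CM_j^{1/2}$. We have $\sum_{j\ \rm bad}\rho^N\leq C\varepsilon$ by the definition of bad indices, and $\sum_{j\ \rm bad}\rho^NM_j\leq C$ by Lemma \ref{basic}(1). The Cauchy-Schwarz inequality gives
$$
\sum_{j\ \rm bad}\rho^N(\theta_jk_j)^{1/4}\leq C\varepsilon^{1/2}.
$$

\noindent{\bf Iteration.} The numbers $\theta\rho/(6k^2)$ and $\theta_j\rho/(6k_j^2)$ are all bounded below by some $\lambda\in(0,1/2)$ which depends only on $\varepsilon,m,s,\Lambda$. Let $0<r\leq1$ and $0<r'\leq\lambda r$. Adding the estimates of Lemma \ref{rescaling} over $j$, and using the monotonicity of $\Phi$, we find
$$
\mean{B_1}\beta_v(z,r')^{1/4}\,dz\leq C\big(\varepsilon^{1/4}+\varepsilon^{1/2}\big)\Phi(r).
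$$
Fix $\varepsilon$ so that $C(\varepsilon^{1/4}+\varepsilon^{1/2})\leq1/2$. Taking the supremum over $v$ and $r'$ gives $\Phi(\lambda r)\leq\Phi(r)/2$ for $0<r\leq1$. As $\Phi$ is nondecreasing and $\Phi(1)<\infty$, the theorem follows, with $\alpha_0=\min\{1/4,\ \log2/\log(1/\lambda)\}$. \qed

\medskip

\section{Partial regularity for Hamilton-Jacobi equations}

We return to the fields $X_0,\dots,X_m$ on $\Omega$. Throughout this section $H$ is admissible and $u$ is a locally $d$-Lipschitz viscosity solution of \eqref{HJ}. By Lemma \ref{optimality}(1), the Lipschitz condition is automatic when $X_0=0$. Constants may now depend on the fields, on $H$, on a compact set, and on the Lipschitz constant of $u$ near that set.

\begin{thm}[Decay of flatness]\label{main}
There is $\alpha=\alpha(m,s,\Lambda,\gamma)\in(0,1)$ such that, for every compact set $K\subset\Omega$, there are $C,r_0>0$ with
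$$
\int_K\beta_u(x,r)\,dx\leq Cr^\alpha\qquad(0<r\leq r_0).
$$
\end{thm}

\begin{thm}[Partial regularity]\label{partial}
Let $\sigma=\alpha/(4s)$. Then:
\begin{enumerate}
\item $X_iu\in W^{\sigma/p,\,p}_{\rm loc}(\Omega)$ for $0\leq i\leq m$ and $1\leq p<\infty$.
\item There is a set $\Sigma$ of Hausdorff dimension at most $n-\sigma$ such that $u$ is horizontally $C^{1,\alpha/2}$ at every point of $\Omega\setminus\Sigma$.
\end{enumerate}
\end{thm}

\medskip

\noindent{\bf Comparison with the free group}

Choose a basis $\{Z_I\}$ of the Lie algebra of $F$ made of iterated brackets of the generators, and let $X_I$ be the same brackets of the fields $X_i$. For $y=\exp(\sum y_IZ_I)$ near $e$, define
$$
\Theta_x(y)=e^{\sum y_IX_I}x.
$$
The following standard estimate says that this is almost an action of $F$ on $\Omega$.

\begin{lem}\label{action}
For each compact set $K\subset\Omega$ there are $C,\rho_1>0$ such that, if $x\in K$, $\rho\leq\rho_1$, $d(e,y)\leq\rho$ and $\|h\|\leq\rho$, then
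$$
d\big(E_{\Theta_x(y)}(h),\,\Theta_x(yS(h))\big)\leq C\rho^{1+1/s}.
$$
Moreover $d(x,\Theta_x(y))\leq C\,d(e,y)$.
\end{lem}
\begin{proof}
Realize $F$ in the algebra of noncommutative polynomials in $Z_0,\dots,Z_m$, truncated above degree $s$. Then $S(h)$ is the truncated series of iterated integrals of $h$; see \cite{Chen}. The components of degree $j$ of $y$, $\log y$ and $S(h)$ are $O(\rho^j)$. Let $w\mapsto D_w$ be the linear map which takes a word $Z_{i_1}\cdots Z_{i_j}$ to the differential operator $X_{i_1}\cdots X_{i_j}$. For smooth $\varphi$, repeated use of the fundamental theorem of calculus gives, locally uniformly in $x$,
$$
\varphi(E_x(h))=D_{S(h)}\varphi(x)+O(\rho^{s+1}),\qquad\varphi(\Theta_x(y))=D_y\varphi(x)+O(\rho^{s+1}).
$$
Therefore the quantities
$$
\varphi(E_{\Theta_x(y)}(h)),\qquad D_yD_{S(h)}\varphi(x),\qquad D_{yS(h)}\varphi(x),\qquad\varphi(\Theta_x(yS(h)))
$$
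differ by $O(\rho^{s+1})$. Take for $\varphi$ the coordinate functions and use \eqref{ballbox}. For the last assertion, apply the first one to the point $e$ and a control with $S(h)=y$ and $\|h\|=d(e,y)$.
\end{proof}

\begin{prop}\label{approx}
Let $\kappa=\min\{\gamma,1/s\}$ and let $K\subset\Omega$ be compact. There are $C,\rho_2>0$ such that, for every $x\in K$ and $\rho\leq\rho_2$, equation \eqref{model} with the Hamiltonian $H(x,\cdot)$ has a solution $v$ on $B_{2\rho}$ satisfying
$$
|u(\Theta_x(y))-u(x)-v(y)|\leq C\rho^{1+\kappa}\qquad(y\in B_{2\rho}).
$$
\end{prop}
\begin{proof}
Put $w=u\circ\Theta_x-u(x)$. By Lemma \ref{action}, $|w|\leq Cd(e,\cdot)$ on $B_{\rho_1}$. Cutting off and mollifying, we find $g\in C_c^\infty(F)$ such that
$$
|g-w|\leq\rho^2\ \text{ on }B_{\rho_1/2},\qquad|g|\leq C\,d(e,\cdot)+\rho^2\ \text{ on }F.
$$
For $y\in F$ with $T:=t(y)+3\rho>0$, define
\begin{equation}\label{value}
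v(y)=\inf_{a\in L^2([0,T];\R^m)}J(y,a),\qquad J(y,a)=g\big(yS(1,a)^{-1}\big)+\int_0^TL(x,a).
\end{equation}
In terms of $\tilde a=a(T\,\cdot)\in L^2([0,1];\R^m)$ we have
$$
J(y,a)=g\big(y\,\delta_T(S(1,\tilde a))^{-1}\big)+T\int_0^1L(x,\tilde a).
$$
Since $g$ is bounded, \eqref{lagr} allows us to restrict $\tilde a$ to a bounded subset of $L^2$, locally uniformly in $y$. So $v$ is locally the infimum of a family of functions with a common Euclidean Lipschitz constant. It is the value function of a control problem with initial cost $g$ on $\{t=-3\rho\}$, and the usual dynamic programming argument \cite{BCD} shows that it is a viscosity solution of $Z_0v+H(x,Zv)=0$.

Now let $y\in B_{2\rho}$, so that $\rho<T<5\rho$. We have $d(e,yS(1,a)^{-1})\leq7\rho+\int|a|$. The growth of $g$ and \eqref{lagr} then give
$$
J(y,0)\leq C\rho,\qquad J(y,a)\geq\frac1{8\Lambda}\int_0^T|a|^2-C\rho.
$$
Hence the infimum in \eqref{value} may be taken over the set $\mathcal A$ of controls with $\int|a|^2\leq C_1\rho$. We choose $C_1\geq5R^2$, where $R$ is given by Lemma \ref{optimality}(2) for a compact neighborhood of $K$.

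For $a\in\mathcal A$ we have $\|(1,a)\|\leq C\rho$. So, for small $\rho$, there is a path $x_a$ with control $(1,a)$ which ends at $\Theta_x(y)$, and it stays within $d$-distance $C\rho$ of $x$. By the two parts of Lemma \ref{optimality},
\begin{equation}\label{value2}
w(y)=\inf_{a\in\mathcal A}\Big\{u(x_a(0))-u(x)+\int_0^TL(x_a,a)\Big\}.
\end{equation}
The reversed control $h(\cdot)=-(1,a(T-\cdot))$ satisfies $S(h)=S(1,a)^{-1}$ and $E_{\Theta_x(y)}(h)=x_a(0)$. Lemma \ref{action}, with $C\rho$ in place of $\rho$, shows that
$$
\big|u(x_a(0))-u(x)-g\big(yS(1,a)^{-1}\big)\big|\leq C\rho^{1+1/s}+\rho^2.
$$
By \eqref{lagr}, the integrals in \eqref{value} and \eqref{value2} differ by at most $C\rho^\gamma\int_0^T(1+|a|^2)\leq C\rho^{1+\gamma}$. Comparing the two infima, we conclude that $|w(y)-v(y)|\leq C\rho^{1+\kappa}$.
\end{proof}

\medskip

\begin{center}
{\bf Proof of Theorem \ref{main}.}
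\end{center}

Let $K'\subset\Omega$ be a compact neighborhood of $K$. Given a small $r$, define $\rho$ by $r=\rho^{1+\kappa/2}$. Fix $x\in K'$, and let $v$ be given by Proposition \ref{approx}. For $y\in B_\rho$ and $\|h\|\leq r$, that proposition and Lemma \ref{action} give
$$
u(E_{\Theta_x(y)}(h))-u(\Theta_x(y))=v(yS(h))-v(y)+O(\rho^{1+\kappa}).
$$
Consequently
$$
\beta_u(\Theta_x(y),r)\leq\beta_v(y,r)+C\rho^{\kappa/2}.
$$
On $B_{2\rho}$ we have $|v-\ell_0|\leq C_2\rho$, where $\ell_0=-H(x,0)t$ and $C_2$ does not depend on $x$ or $\rho$. Apply Lemma \ref{rescaling} with $p=0$, $c=0$, $\theta=12C_2+1+\sup_{K'}|D_pH(\cdot,0)|$ and $k=2\theta$. Together with Theorem \ref{decay}, it shows that the mean of $\beta_v(\cdot,r)^{1/4}$ on $B_\rho$ is at most $C(r/\rho)^{\alpha_0}$. Since $\alpha_0\leq1/4$, we obtain
\begin{equation}\label{local}
\mean{B_\rho}\beta_u(\Theta_x(y),r)^{1/4}\,dy\leq C\rho^{\kappa\alpha_0/2}=Cr^\alpha,\qquad\alpha:=\frac{\kappa\alpha_0}{2+\kappa}.
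\end{equation}

For fixed $y\in B_\rho$, the map $x\mapsto\Theta_x(y)$ is the time-one flow of a vector field whose $C^1$ norm near $K'$ is $O(\rho)$. For small $\rho$ its Jacobian is at most $2$, and the image of $K'$ contains $K$. Integrating \eqref{local} over $x\in K'$ we therefore get $\int_K\beta_u(x,r)^{1/4}dx\leq Cr^\alpha$. Finally, $\beta_u$ is bounded by the Lipschitz constant of $u$, so $\beta_u\leq C\beta_u^{1/4}$. \qed

\medskip

\begin{center}
{\bf Proof of Theorem \ref{partial}.}
\end{center}

We work on a closed Euclidean ball $K\subset\Omega$, and we apply Theorem \ref{main} on slightly larger ones. Define
$$
q_r(x)=\Big(\frac{u(e^{rX_i}x)-u(x)}{r}\Big)_{0\leq i\leq m}.
$$
If $|u(E_x(h))-u(x)-q\cdot\bar h|\leq br$ whenever $\|h\|\leq r$, then constant controls show that $|q-q_r(x)|\leq Cb$. Hence
\begin{equation}\label{slope}
\sup_{\|h\|\leq r}|u(E_x(h))-u(x)-q_r(x)\cdot\bar h|\leq Cr\beta_u(x,r),
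\end{equation}
and in particular
\begin{equation}\label{dyadic}
|q_{r/2}(x)-q_r(x)|\leq C\beta_u(x,r).
\end{equation}
By Gronwall's inequality, $|E_x(h)-E_{x'}(h)|\leq C|x-x'|$ for small $\|h\|$. By \eqref{ballbox}, $u$ is locally H\"older continuous with exponent $1/s$. It follows that
\begin{equation}\label{holder}
|q_r(x)-q_r(x')|+|\beta_u(x,r)-\beta_u(x',r)|\leq C|x-x'|^{1/s}/r.
\end{equation}

(1) The functions $q_r$ are uniformly bounded and tend to $\XX u$ in the sense of distributions. Summing \eqref{dyadic} over the scales $2^{-j}r$ and using Theorem \ref{main}, we see that $\|\XX u-q_r\|_{L^1}\leq Cr^\alpha$ on compact sets. For small $w\in\R^n$, take $r=|w|^{1/(2s)}$. Then \eqref{holder} gives
$$
\int_K|\XX u(x+w)-\XX u(x)|\,dx\leq C(r^\alpha+r)\leq C|w|^{2\sigma}.
$$
Since $\XX u$ is locally bounded, the same estimate holds with the integrand raised to any power $p\geq1$. As $|w|^{2\sigma}|w|^{-n-\sigma}$ is integrable near the origin, the Gagliardo seminorm of order $\sigma/p$ and exponent $p$ is finite on $K$.

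(2) Let $\Sigma_r=\{x\in K:\beta_u(x,r)>r^{\alpha/2}\}$ and $\delta=r^{2s}$. By \eqref{holder}, for small $r$ we have $\beta_u(\cdot,r)>r^{\alpha/2}/2$ on the Euclidean $\delta$-neighborhood of $\Sigma_r$. By Theorem \ref{main}, this neighborhood has volume at most $Cr^{\alpha/2}=C\delta^\sigma$. So $\Sigma_r$ can be covered by $C\delta^{\sigma-n}$ Euclidean balls of radius $\delta$. The series $\sum_j2^{-2sj(D+\sigma-n)}$ converges for each $D>n-\sigma$, and therefore the set
$$
\Sigma_K=\limsup_{j\to\infty}\Sigma_{2^{-j}}
$$
has Hausdorff dimension at most $n-\sigma$.

If $x\in K\setminus\Sigma_K$, then $\beta_u(x,2^{-j})\leq2^{-j\alpha/2}$ for all large $j$. By \eqref{dyadic} there is a vector $q$ such that $q_{2^{-j}}(x)=q+O(2^{-j\alpha/2})$. By \eqref{slope},
$$
u(E_x(h))=u(x)+q\cdot\bar h+O(\|h\|^{1+\alpha/2}).
$$
We let $\Sigma$ be the union of the sets $\Sigma_K$ over countably many balls $K$ covering $\Omega$. \qed

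\begin{rem}
Suppose that $d$-balls of small radius $\delta$ have volume comparable to $\delta^Q$, locally uniformly, as in a Carnot group of homogeneous dimension $Q$. By \eqref{ballbox}, the volume bound in the last proof also lets us cover $\Sigma_r$ by $C\delta^{\sigma-Q}$ such balls. So $\Sigma$ has dimension at most $Q-\sigma$ with respect to $d$.
\end{rem}

\begin{rem}
Simple examples show the role of the hypotheses. For the single field $X_1=\partial_1$ on $\R^2$, the function $-|x_1-f(x_2)|$ is a viscosity solution of $|X_1u|=1$ for every continuous $f$. Its singular set is the graph of $f$, which may have dimension two, so H\"ormander's condition cannot be omitted. Convexity without uniform convexity is not enough, because every Lipschitz function of $x_2$ solves $H(Du)=0$ when $H(p)=p_1$. Nor is it enough that the equation hold almost everywhere: any measurable function on $\R$ with values $\pm1$ is the derivative of a Lipschitz function satisfying $|u'|=1$ in that sense.
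\end{rem}

\medskip

\section{Singular sets of distance functions}

Let $M$ be a connected $n$-dimensional manifold, with the sub-Riemannian structure generated by smooth fields $X_1,\dots,X_m$ whose brackets of length at most $s$ span $TM$. Here $X_0=0$, and controls take values in $\R^m$. For a nonempty closed set $A\subset M$ we put $d_A=d(\cdot,A)$.

\begin{thm}\label{distance}
There is $\sigma=\sigma(m,s)>0$ such that, for every such $M$ and $A$, we have $X_id_A\in W^{\sigma,1}_{\rm loc}(M\setminus A)$ for $1\leq i\leq m$. Moreover, for all $x\in M\setminus A$ outside a set of Hausdorff dimension at most $n-\sigma$:
\begin{enumerate}
\item $d_A$ is horizontally $C^{1,\sigma}$ at $x$, with a horizontal gradient $q\in\R^m$.
\item If $a:[0,T]\to\R^m$, with $|a|=1$, is the control of a shortest curve from $A$ to $x$, then
$$
\frac1r\int_{T-r}^T|a(t)-q|^2\,dt=O(r^\sigma)\quad\text{as }r\to0.
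$$
In particular, all shortest curves from $A$ to $x$ are differentiable at $x$, and they arrive with the same velocity.
\end{enumerate}
\end{thm}
\begin{proof}
The function $d_A$ is $1$-Lipschitz, so $|X\varphi(x)|\leq1$ whenever $\varphi$ touches it from above at $x$. For $x\notin A$ and small $r$, an almost shortest curve provides a point $x_r$ with $d(x,x_r)\leq r$ and $d_A(x_r)\leq d_A(x)-r+r^2$. So $|X\varphi(x)|\geq1$ whenever $\varphi$ touches $d_A$ from below at $x$. Thus $d_A$ solves \eqref{HJ} off $A$, with $H(p)=(|p|^2-1)/2$ and $\Lambda=\gamma=1$. Theorem \ref{partial}, applied in countably many charts, gives the Sobolev regularity and (1).

At a point where (1) holds we have $|q|\leq1$. Going backwards from $x$ along a shortest curve for time $r$ decreases $d_A$ by exactly $r$. Hence $q\cdot\int_{T-r}^Ta=r+O(r^{1+\sigma})$, and
\[
\int_{T-r}^T|a-q|^2\leq2r-2q\cdot\int_{T-r}^Ta=O(r^{1+\sigma}).\qedhere
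\]
\end{proof}

We now show that the codimension in Theorem \ref{distance} must tend to zero as the step grows.

\begin{thm}\label{example}
Let $\mathbb G$ be any Carnot group of step $s\geq3$ and dimension $n-1$, and give $M=\mathbb G\times\R$ the product structure. There is a compact set $A\subset M$ such that the singular set of $d_A$ in $M\setminus A$ has Hausdorff dimension at least $n-2/s$.
\end{thm}
\begin{proof}
We use exponential coordinates on $\mathbb G$. Let $d$ be its distance, $Q$ its homogeneous dimension, and $B$ its closed unit ball.

\smallskip

\noindent{\bf Step 1. A compact set of positive measure.} For $j\geq1$ put $r_j=2^{-j}$ and $\eta_j=cr_j/j^2$, where $c\in(0,1/2)$. Let $\{x_{j,i}\}_i$ be a maximal $r_j$-separated subset of $B$; it has at most $Cr_j^{-Q}$ points. Since the volume of a ball of radius $r$ is a constant times $r^Q$, the open set
$$
U_j=\bigcup_i\{x:\ |d(x,x_{j,i})-r_j|<\eta_j\}
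$$
has measure at most $C\eta_j/r_j=Cc/j^2$. Fix $c$ so small that the compact set $K=B\setminus\bigcup_jU_j$ has positive measure. For $x\in K$, let $i_j(x)$ be the least index $i$ with $d(x,x_{j,i})<r_j$. For $x,x'\in K$ we have
\begin{equation}\label{cells}
\begin{aligned}
i_j(x)=i_j(x')&\implies d(x,x')<2r_j,\\
i_j(x)\neq i_j(x')&\implies d(x,x')\geq2\eta_j.
\end{aligned}
\end{equation}
Indeed, if $i=i_j(x)<i_j(x')$, then $d(x,x_{j,i})\leq r_j-\eta_j$ and $d(x',x_{j,i})\geq r_j+\eta_j$.

\smallskip

\noindent{\bf Step 2. A random graph.} Let $\omega_{j,i}$ be independent random variables, uniformly distributed in $[0,1]$, and define
$$
g(x)=\sum_{j\geq1}\eta_j^2\,\omega_{j,i_j(x)},\qquad x\in K.
$$
By \eqref{cells}, and because $\eta_{j+1}\leq\eta_j/2$,
\begin{equation}\label{quadratic}
|g(x)-g(x')|\leq\sum_{j:\ 2\eta_j\leq d(x,x')}\eta_j^2\leq\frac13\,d(x,x')^2.
\end{equation}
We claim that the graph $\Gamma$ of $g$ almost surely has dimension at least $n-2/s$. We use the potential theoretic method \cite{Falconer}: a set which carries a nonzero measure of finite $D$-energy has dimension at least $D$.

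Fix $1<D<n-2/s$, and choose $\nu\in(2,s)$ with $D<n-\nu/s$. Given $x\neq x'$ in $K$, let $j$ be the least index with $2r_j\leq d(x,x')$. Then $r_j\geq d(x,x')/4$ and $i_j(x)\neq i_j(x')$. Conditioning on all the variables except $\omega_{j,i_j(x)}$, we see that $g(x)-g(x')$ has a density bounded by $\eta_j^{-2}\leq Cd(x,x')^{-\nu}$. Therefore
$$
\mathbb E\big(|x-x'|^2+|g(x)-g(x')|^2\big)^{-D/2}\leq C\,d(x,x')^{-\nu}\,|x-x'|^{1-D}.
$$
Put $y=x^{-1}x'\in\R^{n-1}$, and let $y_*$ be a fixed coordinate in the last layer. Then $|y|\leq C|x-x'|$ and $|y_*|^{1/s}\leq Cd(x,x')$. So the integral of the right-hand side over $K\times K$ is at most
$$
C\int_{|y|\leq C}|y_*|^{-\nu/s}\,|y|^{1-D}\,dy.
$$
This is finite, because $\nu/s<1$ and $\nu/s+D-1<n-1$. Hence the image of Lebesgue measure on $K$ under $x\mapsto(x,g(x))$ almost surely has finite $D$-energy. Letting $D$ increase to $n-2/s$ along a sequence proves the claim. We fix a realization of $g$ for which it holds.

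\smallskip

\noindent{\bf Step 3. The set $A$.} Let $A=\{(x,g(x)\pm1):x\in K\}$, which is compact by \eqref{quadratic}. The squared distance between two points $(x,t)$ and $(x',t')$ of $M$ is $d(x,x')^2+|t-t'|^2$. Let $x,x'\in K$ and $|t-g(x)|\leq1/2$, and put $b=g(x)\pm1-t$, so that $|b|\leq3/2$. By \eqref{quadratic}, the squared distance from $(x,t)$ to $(x',g(x')\pm1)$ is
$$
d(x,x')^2+\big(b+g(x')-g(x)\big)^2\geq d(x,x')^2+b^2-3|g(x')-g(x)|\geq b^2,
$$
with equality for $x'=x$. It follows that
$$
d_A(x,t)=1-|t-g(x)|\qquad(x\in K,\ |t-g(x)|\leq1/2).
$$
So $\Gamma$ does not meet $A$, and at no point of $\Gamma$ does $d_A$ have a derivative along the horizontal field $\partial_t$.
\end{proof}

For instance, in the product of the Engel group with a line, which has dimension five, the singular set of a distance function can have dimension at least $13/3$. Theorems \ref{distance} and \ref{example} do not determine the best exponent.

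\begin{op}
In step $s\geq2$, does the singular set of $d_A$ in $M\setminus A$ always have Hausdorff dimension at most $n-2/s$? Does Theorem \ref{main} hold for the eikonal equation with every $\alpha<1$?
\end{op}

\end{document}
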